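# Whitham asymptotics for the semiclassical sine-Gordon Cauchy problem: analyticity is necessary and sufficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buckingham and Miller proved small-time elliptic-function asymptotics for fluxon condensates, which are multisoliton substitutes for the solution of the semiclassical sine-Gordon Cauchy problem. We prove their formulas for the solution itself. More generally, we give a complete asymptotic expansion for arbitrary analytic data off the separatrix. We also prove the converse: for smooth, nonvanishing pure-impulse data off the separatrix, the formulas hold near a point only if the data are analytic there. This is true even in the rotational regime, where the Whitham equations are hyperbolic.

## 1. Known results and what is new

We study
$$\epsilon^2(u_{tt}-\Delta u)+V'(u)=0,\qquad u(x,0)=F(x),\quad \epsilon u_t(x,0)=G(x),\qquad x\in\mathbb R^d, \tag{1}$$
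as $\epsilon\downarrow0$. The sine-Gordon equation is the case $d=1$, $V=-\cos u$.

Buckingham and Miller [BM1, Theorems 1.1 and 1.2] take $F=0$ and $\epsilon=\epsilon_N=\|G\|_1/(4\pi N)$. Their $G$ is even, negative, integrable, bell-shaped and analytic, with $G(0)<-2$. It also satisfies conditions at $0$ and $\infty$ and an irrationality condition. They prove modulated-wave formulas with error $O(\epsilon)$ for small $t$, away from the points where $|G|=2$ and from two curves $t=t_\pm(x)$ through the origin.

Those formulas describe the *fluxon condensate* $u_N$, obtained by replacing the scattering data with their WKB approximation. The authors call this "admittedly an *ad hoc* step". For $G=-4A\operatorname{sech}x$ the condensate solves (1), but in general it is only known to match the data to $O(\epsilon)$. The waves are spectrally unstable, with growth rates of order $1/\epsilon$ [JMMP], so a stability estimate cannot propagate this error. The later results near the separatrix [BM2] and near the gradient catastrophe [LM] also concern condensates.

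Without integrability, Whitham's approximation has been justified for gauge-invariant equations of Schrödinger type [Ge, DS, BKS]. For the defocusing cubic equation, whose modulation system is hyperbolic, Sobolev regularity suffices [BKZ]. The difficulty of the case without gauge symmetry is discussed in [DSS]. The nearest precedent for Theorem 1 below is Lebeau's strongly nonlinear geometric optics for $\Box u+u^p=0$ [Le], and I claim no priority for power nonlinearities.

This paper proves the following.

1. The formulas of [BM1] hold for the **true solution** of (1), for all small $\epsilon$ and with no exceptional curves. Off the separatrix, the only hypothesis on $G$ is local analyticity. This also justifies the condensate approximation for small times (Corollary 2).
2. There is an expansion **to all orders**, for general analytic $F$, $G$ and $V$, in every dimension (Theorem 1).
3. Analyticity is **necessary**, including in the "modulationally stable" rotational case (Theorem 3).

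As in [BM1], the time interval is small and independent of $\epsilon$. I do not claim that it is as long as theirs, and I prove nothing at the separatrix itself.

## 2. Results

Let $V$ be real analytic on $\mathbb R$. Put $w=(u,p)$ and $H=p^2/2+V(u)$. Call a point $w_*$ *regular* if one of the following holds:

- it lies on a nonconstant closed orbit of $\dot u=p$, $\dot p=-V'(u)$;
- it is an equilibrium with $V''>0$;
- $V$ is periodic and $H(w_*)>\max V$.

For sine-Gordon, regular means $H(w_*)\ne1$.

Near the orbit of a regular point, the action $I=\frac1{2\pi}\oint p\,du$ is an analytic function of $H$, and $\Omega(I)=dH/dI>0$ is the frequency. At an equilibrium this follows from the analytic Morse lemma. Let
$$Y=(I_p,-I_u)=\Omega^{-1}(p,-V').$$
Let $R_\theta$ be the flow of $Y$, and let $U(\theta,w)$ be the first component of $R_\theta w$. The flow is $2\pi$-periodic, except that in the third case $u$ shifts by a period of $V$. We write $\langle\cdot\rangle$ for the average over $\theta$.

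Away from equilibria we use an angle $\varphi$ with $Y\varphi=1$. Then
$$u_\varphi p_I-u_Ip_\varphi=1,\qquad I_p=u_\varphi=p/\Omega,\qquad \varphi_p=-u_I .$$
By adding a function of $I$ to $\varphi$ we normalize it so that $\langle p\,u_I\rangle=0$.

Whitham's system for the phase $\Phi$ and the action $a$ is
$$\Phi_t=\sqrt{\Omega(a)^2+|\nabla\Phi|^2},\qquad \partial_t\frac{a\Phi_t}{\Omega(a)}=\nabla\cdot\frac{a\nabla\Phi}{\Omega(a)},\qquad (\Phi,a)|_{t=0}=(0,I(F,G)). \tag{2}$$
Near $\nabla\Phi=0$ this is a first-order Cauchy–Kovalevskaya system for $(\nabla\Phi,a)$. For analytic data it therefore has a unique local analytic solution.

**Theorem 1.** *Let $F,G$ be real analytic near $x_0$, and let $w_*=(F,G)(x_0)$ be regular. There is a neighborhood $\mathcal N$ of $(x_0,0)$ on which (1) has a unique smooth solution for all small $\epsilon$. There are analytic functions $U_j(\theta,x,t)$ such that, for every $n\ge1$ and $|\nu|\le1$,*
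$$\sup_{\mathcal N}\Big|(\epsilon\partial_{x,t})^\nu\Big(u-\sum_{j<n}\epsilon^jU_j(\Phi/\epsilon,x,t)\Big)\Big|=O(\epsilon^n). \tag{3}$$
*For $j\ge1$, $U_j$ is $2\pi$-periodic in $\theta$. The leading term is $U_0=U(\theta,Z_0(x,t))$, where $Z_0$ is analytic, $Z_0(x,0)=(F,G)(x)$, and $I(Z_0)=a$.*

*Near any initial point at which $(F,G)$ is not an equilibrium, the angle $\psi=\varphi(Z_0)$ is the phase component of the analytic solution of the linearization of (2), with initial phase $\varphi(F,G)$ and initial action $0$.*

**Corollary 2.** *Consider sine-Gordon with $F=0$. Let $G$ be analytic, with $|G|\neq2$, on an open set $\mathcal X$. On a neighborhood $\mathcal O$ of $\mathcal X\times\{0\}$ we have $Z_0=(0,g)$, with $g(x,0)=G(x)$. Put $\omega=\Omega(I(0,g))$ and $s=\Phi/(\epsilon\omega)$. Then, locally uniformly in $\mathcal O$,*
$$\Big(\cos\frac u2,\ \sin\frac u2,\ \epsilon u_t\Big)=O(\epsilon)+
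\begin{cases}\big(\operatorname{dn},\ \frac g2\operatorname{sn},\ \frac{g\Phi_t}{\omega}\operatorname{cn}\big)\big(s;\frac{g^2}4\big),&|g|<2,\\[4pt]
\big(\operatorname{cn},\ \operatorname{sn},\ \frac{g\Phi_t}{\omega}\operatorname{dn}\big)\big(\frac{gs}2;\frac4{g^2}\big),&|g|>2.\end{cases} \tag{4}$$

*Under the hypotheses of [BM1], these are the formulas of [BM1, Theorems 1.1 and 1.2]. Consequently, for $\epsilon=\epsilon_N$,*
$$u_N-u=O(\epsilon)\pmod{4\pi},\qquad \epsilon\,\partial_t(u_N-u)=O(\epsilon),$$
*locally uniformly in the intersection of $\mathcal O$ with the regions $S_{\mathsf L}\cup S_{\mathsf R}$ of those theorems.*

For $G=-4A\operatorname{sech}x$ we have $u_N=u$, so the curves $t=t_\pm(x)$ are also removed, near the origin, for that condensate. I do not remove them for other condensates.

**Theorem 3.** *Consider sine-Gordon with $F=0$. Let $G$ be $C^\infty$ near $x_0$, and let $G_0=G(x_0)\notin\{0,\pm2\}$. The following are equivalent.*

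*(i) $G$ is real analytic near $x_0$.*

*(ii) Formula (4) holds uniformly near $(x_0,0)$ with error $o(1)$, for some $\Phi\in C^1$ and some continuous $g$ that satisfy $\Phi=0$, $\Phi_t=\omega$ and $g=G$ at $t=0$.*

*(iii) With $H=p^2/2-\cos u$,*
$$\lim_{r\downarrow0}\ \limsup_{\epsilon\downarrow0}\ \sup_{|x-x_0|+|t|<r}\Big(|\epsilon u_x|+|H(u,\epsilon u_t)-H(0,G_0)|\Big)=0 .$$

For $|G|<2$ the system (2) is elliptic, and one expects analyticity to be necessary; compare [Me]. For $|G|>2$ it is strictly hyperbolic [BM1, §1], so it has a smooth local solution for every smooth $G$. Theorem 3 shows that this solution fails to describe $u$ near *every* point at which $G$ is not analytic. The error is of order one and occurs at times tending to zero.

## 3. Proof of Theorem 1 and Corollary 2

We use the phase as the time variable, so that the solution does not oscillate in the other variables. We then remove all singular terms and solve a truncated problem uniformly in $\epsilon$. The truncation error is exponentially small, which beats the instability for a short time. This last principle comes from analytic WKB theory [Ge, Le].

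### 3.1. Coordinates

Put $\omega=\Omega(a)$ and $\mathbf n=\omega^{-1}(\Phi_t\partial_t-\nabla\Phi\cdot\nabla)$. Let $\tau=\Phi$, and define $y$ by $\mathbf ny=0$, $y|_{t=0}=x-x_0$. These are analytic coordinates near $(x_0,0)$, and $\mathbf n=\omega\partial_\tau$.

Write $dx\,dt=\rho\,dy\,d\tau$ and $\partial_i=\partial/\partial y_i$. Since $d\tau$ is Lorentz-orthogonal to each $dy_i$,
$$\partial_t^2-\Delta=\rho^{-1}\partial_\tau(\rho\omega^2\partial_\tau\,\cdot)-\omega L,\qquad Lu=(\rho\omega)^{-1}\partial_i(\rho\gamma^{ij}\partial_ju),$$
with $\gamma^{ij}$ analytic and symmetric.

Let $b=\partial_\tau\log(\rho\omega)=\omega^{-1}\operatorname{div}\mathbf n$. The second equation of (2) says $\operatorname{div}(a\mathbf n)=0$. Also
$$\operatorname{div}\mathbf n=\partial_t\sqrt{1+|\nabla\Phi|^2/\omega^2}-\nabla\cdot(\nabla\Phi/\omega)$$
vanishes at $t=0$. Hence
$$a_\tau=-ba,\qquad b|_{\tau=0}=0. \tag{5}$$
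With $p=\epsilon\omega u_\tau$ and $e_2=(0,1)$, problem (1) becomes
$$w_\tau=\frac{\Omega(I(w))}{\epsilon\omega}Y(w)+(-bp+\epsilon Lu)\,e_2,\qquad w|_{\tau=0}=(F,G). \tag{6}$$

### 3.2. A system with no singular terms

Since $\langle pI_p\rangle=I$, there is an analytic function $S(w)$ with
$$YS=pI_p-I,\qquad\langle S\rangle=0 .$$
Explicitly, $S(w)=\frac1{2\pi}\int_0^{2\pi}(\theta-\pi)(pI_p)(R_\theta w)\,d\theta$.

We take as unknown $X=(Z,J)\in\mathbb R^2\times\mathbb R$. The redundant unknown $J$ measures the deviation of the action from $a$; a similar device appears in [AC]. Define
$$w=(u,p)=R_\theta Z,\qquad K=J-bS(w),$$
$$\mu=\frac K\omega\int_0^1\Omega'(a+\sigma\epsilon K)\,d\sigma,\qquad f=-bp+\epsilon Lu .$$
With $\theta=\tau/\epsilon$, consider
$$\begin{aligned}Z_\tau&=\mu Y(Z)+f\,(DR_\theta(Z))^{-1}e_2,\\
J_\tau&=-bK+b_\tau S+b\mu\,YS+bfS_p+I_p\,Lu,\end{aligned}\qquad X|_{\tau=0}=(F,G,0). \tag{7}$$
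In the second line, $S$, $YS$, $S_p$ and $I_p$ are evaluated at $w$. The right side of (7), denoted $\mathcal F(\theta,\tau,X;\epsilon)$, is $2\pi$-periodic in $\theta$ and analytic at $\epsilon=0$.

*Every solution of (7) gives a solution of (6).* Indeed, the first line gives $w_\tau=(\epsilon^{-1}+\mu)Y(w)+fe_2$. Therefore
$$I(w)_\tau=-b(I+YS)+\epsilon I_pLu,\qquad K_\tau=-bK-\epsilon^{-1}b\,YS+I_pLu .$$
By (5), the quantity $Q=I(w)-a-\epsilon K$ satisfies $Q_\tau=-bQ$ and $Q|_{\tau=0}=0$. So $Q=0$, and then $\epsilon^{-1}+\mu=\Omega(I(w))/(\epsilon\omega)$. This computation uses no property of the operator $L$.

### 3.3. Formal solution

We seek $X\sim\sum\epsilon^jX_j(\theta,\tau,y)$, periodic in $\theta$, with $(\epsilon^{-1}\partial_\theta+\partial_\tau)X=\mathcal F$. Then $X_0=(Z_0,J_0)$ is independent of $\theta$ and must solve
$$\partial_\tau X_0=\langle\mathcal F(\cdot,\tau,X_0;0)\rangle,\qquad X_0|_{\tau=0}=(F,G,0). \tag{8}$$
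At $\epsilon=0$ the first line of (7) contains no $y$-derivatives. The second contains at most two derivatives of $Z$ and none of $J$. So (8) is a first-order system for $(Z_0,\nabla_yZ_0,J_0)$, and the Cauchy–Kovalevskaya theorem solves it. The equation at order $\epsilon^0$ then determines $X_1-\langle X_1\rangle$.

At order $\epsilon^j$, $j\ge1$, the equation is
$$\partial_\theta X_{j+1}+\partial_\tau X_j=D_X\mathcal F(\theta,\tau,X_0;0)X_j+(\text{terms in }X_0,\dots,X_{j-1}).$$
Its mean is the linearization of (8) for $\langle X_j\rangle$, with a known source. We choose the initial data so that $X_j(0,0,y)=0$. The mean-free part then determines $X_{j+1}-\langle X_{j+1}\rangle$.

All the $X_j$ are holomorphic in $(\tau,y)$ on one domain $\mathcal D=\{\max|y_i|+\lambda'|\tau|<r'\}$. This is the linear Cauchy–Kovalevskaya theorem [Wa]: for $r'$ small and $\lambda'$ large, depending only on the coefficients, data and sources holomorphic on $\mathcal D$ give a solution holomorphic on $\mathcal D$.

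### 3.4. The leading term

The flow $R_\theta$ preserves $dI$ and $d\varphi$. Applying $dI$ to the $Z$-component of (8) gives
$$I(Z_0)_\tau=-b\langle pI_p\rangle=-bI(Z_0),$$
so $I(Z_0)=a$. Applying $d\varphi$, and using $\langle S\rangle=\langle pu_I\rangle=0$, gives
$$\psi_\tau=\Omega'(a)J_0/\omega. \tag{9}$$

In action-angle variables, $S_\varphi=pu_\varphi-I$, whence $\partial_\varphi S_I=\partial_\varphi(pu_I)$. Both $S_I$ and $pu_I$ have mean zero, so they are equal. It follows that
$$S_p=S_Iu_\varphi-S_\varphi u_I=Iu_I,\qquad\langle pS_p\rangle=0 .$$
Also $\langle YS\rangle=\langle S\,YS\rangle=0$. The $J$-component of (8) thus reduces to $\partial_\tau J_0=-bJ_0+\langle u_\theta Lu\rangle$.

The expression $\gamma^{ij}\partial_iu_\theta\,\partial_ju$ is the $\theta$-derivative of a periodic function, and
$$\langle u_\theta\,\partial_ju\rangle=\langle u_\varphi^2\rangle\partial_j\psi+\langle u_\varphi u_I\rangle\partial_ja=(a/\omega)\,\partial_j\psi .$$
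Therefore
$$\partial_\tau(\rho\omega J_0)=\partial_i\big(\rho\gamma^{ij}(a/\omega)\,\partial_j\psi\big). \tag{10}$$
Equations (9) and (10) are exactly the linearization of (2) in the direction $(\psi,J_0)$, written in the coordinates $(\tau,y)$.

### 3.5. The truncated system

For a power series $v=\sum v_\nu y^\nu$, let $\|v\|_r=\sum|v_\nu|r^{|\nu|}$. This is a Banach algebra norm. Let $\Pi$ keep the terms with $|\nu|\le1/\epsilon$. It is a contraction, and for $r'<r$,
$$\|\partial_iv\|_{r'}\le\frac{\|v\|_r}{r-r'},\qquad \|\epsilon\partial_i\Pi v\|_r\le\frac{\|v\|_r}r,\qquad\|(1-\Pi)v\|_{r'}\le\Big(\frac{r'}r\Big)^{1/\epsilon}\|v\|_r. \tag{11}$$
We solve (7) with $L$ replaced by
$$L_\epsilon u=(\rho\omega)^{-1}\partial_i(\rho\gamma^{ij}\,\Pi\,\partial_ju).$$

The coefficient functions in (7) are bounded and holomorphic on a fixed polydisc about $(y,Z,J)=(0,w_*,0)$, uniformly in real $\theta$ and small $\tau,\epsilon$. Hence there is $\delta_0>0$ such that, for all small $r$, substituting $X$ into them is bounded and Lipschitz in $\|\cdot\|_r$ on the ball $\|X-(w_*,0)\|_r\le2\delta_0$.

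Fix $r_0,T>0$ so small that $\{\max|y_i|\le4r_0,\ |\tau|\le T\}\subset\mathcal D$ and $\|X_0-(w_*,0)\|_{r_0}\le\delta_0/2$ for $|\tau|\le T$. Write
$$X=\sum_{j\le n}\epsilon^jX_j(\tau/\epsilon,\tau,y)+W,\qquad |W|_r=\|W_Z\|_r+\|\nabla_yW_Z\|_r+\|W_J\|_r ,$$
where $W=(W_Z,W_J)$. The truncated system becomes $W_\tau=\mathcal G(\tau,W)$, $W(0)=0$.

For small $\epsilon$, for $r_0/2\le r'<r\le r_0$, and for $|W|_r,|\tilde W|_r\le\delta_0$, we claim that
$$|\mathcal G(\tau,0)|_{r_0}\le\beta:=C_n\epsilon^n,\qquad|\mathcal G(\tau,W)-\mathcal G(\tau,\tilde W)|_{r'}\le\frac{C_0|W-\tilde W|_r}{r-r'}, \tag{12}$$
with $C_0$ independent of $\epsilon$ and $n$.

The first bound follows from §3.3 and the last inequality in (11). For the second, note that $\nabla_yu=D_ZU(\theta,Z)\nabla_yZ$. By the middle inequality in (11), both $\nabla_yu$ and $\epsilon L_\epsilon u$ are bounded Lipschitz functions of $W$, from $|\cdot|_r$ to $\|\cdot\|_r$. The same therefore holds for every term of (7) except $I_pL_\epsilon u$. That term, and the $y$-gradient of the first line of (7), each cost a single factor $(r-r')^{-1}$. This proves (12).

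We now run the Nirenberg–Nishida iteration [Ni], keeping track of constants. Put $\lambda=16C_0$ and
$$\lambda_k=(2-2^{-k})\lambda,\qquad d_k(r,\tau)=r_0-r-\lambda_k|\tau| .$$
Let $W_0=0$ and $W_{k+1}=\int_0^\tau\mathcal G(s,W_k)\,ds$. We show by induction that
$$|W_{k+1}-W_k|_r\le4^{-k}\beta r_0|\tau|/d_k\qquad\text{where }d_k>0. \tag{13}$$
The case $k=0$ is immediate. Suppose (13) holds up to $k$. Where $d_{k+1}>0$, we have $d_j\ge2^{-j-1}\lambda|\tau|$ for $j\le k$. So there, for small $\epsilon$,
$$|W_k|_r,\ |W_{k+1}|_r\le4\beta r_0/\lambda\le\delta_0 .$$
Put $d(s)=d_{k+1}(r,s)$, and apply (12) at time $s$ with radii $r$ and $r+d(s)/2$. This gives
$$|W_{k+2}-W_{k+1}|_r\le4C_0\,4^{-k}\beta r_0|\tau|\int_0^{|\tau|}\frac{ds}{d(s)^2}\le\frac{4^{-k-1}\beta r_0|\tau|}{d_{k+1}},$$
which proves (13).

The iterates converge to a real solution with $|W|_{3r_0/4}=O(\epsilon^n)$ for $|\tau|\le\min(T,r_0/(16\lambda))$. By (12), also $|W_\tau|_{r_0/2}=O(\epsilon^n)$. Taylor's formula now shows that
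$$u^\sharp:=U(\tau/\epsilon,Z)$$
satisfies (3), where the $U_j$ are the coefficients of the formal series $U(\theta,\sum\epsilon^jZ_j)$.

### 3.6. Return to the wave equation

By §3.2, applied with $L_\epsilon$,
$$\epsilon^2(\partial_t^2-\Delta)u^\sharp+V'(u^\sharp)=\epsilon^2\omega(L_\epsilon-L)u^\sharp=:\mathcal R .$$
Differentiating the truncated system repeatedly shows that each $(\epsilon\partial_\tau)^kX$ is bounded in $\|\cdot\|_r$ for $r<3r_0/4$. By (11), on a fixed real neighborhood of $(x_0,0)$,
$$|(\epsilon\partial_{x,t})^\nu u^\sharp|\le C_\nu\quad(\nu\ne0),\qquad|(\epsilon\partial_{x,t})^\nu\mathcal R|\le C_\nu2^{-1/\epsilon}.$$
Moreover, either $u^\sharp$ is bounded or $V$ is periodic.

Take a smooth cutoff $\chi(x)$ of small support, equal to $1$ near $x_0$. On $\mathbb R^d$, solve
$$\epsilon^2(\partial_t^2-\Delta)v+\chi\,[V'(u^\sharp+v)-V'(u^\sharp)]=-\chi\mathcal R$$
with zero data. Fix an integer $k>d/2$. Let $N(t)$ be the $H^{k+1}\times H^k$ norm of $(v,\epsilon v_t)$ in the variable $x/\epsilon$. While $N\le1$, the standard energy and composition estimates give
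$$N(t)\le\frac C\epsilon\Big|\int_0^t\big(N(s)+\epsilon^{-d/2}2^{-1/\epsilon}\big)\,ds\Big| .$$
Hence $N(t)\le\epsilon^{-d/2}2^{-1/\epsilon}e^{C|t|/\epsilon}$. So $v$ exists for $|t|\le(\log2)/(2C)$. By Sobolev embedding, $v$ and $\epsilon\partial_{x,t}v$ are uniformly exponentially small there.

Let $\mathcal N$ be a small double light cone about $(x_0,0)$ on which $\chi=1$. Then $u=u^\sharp+v$ solves (1) on $\mathcal N$, and it is the only solution there by finite propagation speed. None of the constants that determine $\mathcal N$ depends on $n$. This proves Theorem 1. ∎

### 3.7. Proof of Corollary 2

Suppose $G(x_0)\ne0$. Set $\varphi=0$ on the half-line $u=0$, $\operatorname{sgn}p=\operatorname{sgn}G(x_0)$. Then $u$ is odd and $p$ is even in $\varphi$, so $\langle pu_I\rangle=0$. The analytic solution of (9)–(10) with zero data is zero. Hence $Z_0=(0,g)$. At an isolated zero of $G$ the same conclusion follows by analytic continuation, and the case $G\equiv0$ is trivial.

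The local functions $\Phi$ and $g$ patch together by uniqueness. Formula (4) is (3) with $n=1$, combined with the explicit solution of the pendulum equation.

To compare with [BM1], let $\mathbf K$ be the complete elliptic integral of the first kind. Then
$$\omega=\frac{\pi}{2\mathbf K(g^2/4)}\quad(|g|<2),\qquad\omega=\frac{\pi|g|}{2\mathbf K(4/g^2)}\quad(|g|>2).$$
Their variables are $n_{\rm p}=-\Phi_x/\Phi_t$ and $\mathcal E=g^2/2-1$, and their $J(\mathcal E)$ is our $a$. Their Whitham system expresses conservation of waves and of wave action, which is (2). Their phase is our $\Phi$ in the librational case and $\Phi/2$ in the rotational case.

Their $G$ is analytic at $x=0$ as well. Indeed, their Assumption 1.4 makes $x$ an odd analytic function of $\sqrt{G(0)^2-G^2}$, with nonzero derivative at $0$. Their $n_{\rm p}$ and $\mathcal E$ are analytic, since they come from analytic equations by the implicit function theorem [BM1, §4.3]. They therefore coincide with ours on a neighborhood $\mathcal O$ of $\mathcal X\times\{0\}$. Subtracting the two sets of formulas gives the last assertion. ∎

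## 4. Proof of Theorem 3

Notation in this section is independent of §3. Replacing $u$ by $-u$, we may assume $G_0>0$. Put $p=\epsilon u_t$ and $q=\epsilon u_x$, so that
$$\epsilon(\partial_t\mp\partial_x)(p\pm q)=-\sin u. \tag{14}$$

Corollary 2 gives (i) ⇒ (ii).

Assume (ii). The statement about $H$ in (iii) is immediate. Fix $\delta>0$ and consider boxes of side $O(\epsilon)$ close enough to $(x_0,0)$, with $\epsilon$ small. On each box, $(u,p)$ is within $\delta$ of an $x$-independent solution. Integrate (14) along the two characteristics that end at $(x,t+s)$, and subtract the same identities for the $x$-independent solution. This gives
$$q(x+s,t)-q(x-s,t)=O(\delta),\qquad0\le s\le\epsilon .$$
The mean of $q$ over an $x$-interval of length $\epsilon$ is an increment of $u$, so it is $O(\delta)$ too. Thus $q=O(\delta)$, which proves (iii).

It remains to prove (iii) ⇒ (i). Steps 1 and 2 use the time half of the Lax pair to construct a bounded solution of the spatial Riccati equation that is holomorphic *across* the spectrum. Steps 3 and 4 show that this forces factorial bounds on the WKB coefficients. Step 5 recovers the derivatives of $G$ from these coefficients.

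### Step 1. The Lax pair over a pendulum orbit

Direct computation shows that sine-Gordon is the compatibility condition of $4\epsilon v_x=Av$ and $4\epsilon v_t=Bv$, where
$$A=\begin{pmatrix}ip&2\cos(\alpha-\frac u2)\\2\cos(\alpha+\frac u2)&-ip\end{pmatrix},\qquad B=i\begin{pmatrix}q&2\sin(\alpha-\frac u2)\\2\sin(\alpha+\frac u2)&-q\end{pmatrix}.$$
This is a gauge transform of the Faddeev–Takhtajan pair used in [BM1]. Put $\eta=2\cos\alpha$. Fix $\alpha_0\in(0,\pi/2)$ with $\eta_0=2\cos\alpha_0<G_0/2$, and let $\kappa_0=\sqrt{G_0^2-\eta_0^2}$.

Let $\Gamma$ be the orbit of $\ddot u=-\sin u$ through $(0,G_0)$ in $(\mathbb R/4\pi\mathbb Z)\times\mathbb R$. It is closed; call its period $T_\Gamma$. Take $\alpha=\alpha_0$ and an $x$-independent solution moving on $\Gamma$. Then $A^2=-\kappa_0^2$ and $4\epsilon A_t=[B,A]$. So the time equation preserves the eigenlines $E^\pm(w)$, $w\in\Gamma$, belonging to the eigenvalues $\pm i\kappa_0$.

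Write $\mathsf s=\sin\frac u2$ and $\mathsf c=\cos\frac u2$. For a solution $v\in E^+$, put $\xi=v_1+v_2$. Adding the rows of $Av=i\kappa_0v$, and those of $4\epsilon v_t=Bv$, gives
$$(ip-2\mathsf s\sin\alpha_0)(v_1-v_2)=(i\kappa_0-\eta_0\mathsf c)\,\xi,$$
$$4\epsilon\xi_t=2i\mathsf c\sin\alpha_0\,\xi+i\eta_0\mathsf s\,(v_1-v_2).$$
Since $D:=p^2+4\mathsf s^2\sin^2\alpha_0=G_0^2-\eta_0^2\mathsf s^2>0$, we have $\xi\ne0$ when $v\neq0$, and
$$4\epsilon\,\partial_t\log|\xi|=\epsilon\,\partial_t\log D+\frac{2\kappa_0\,\mathsf s^2\sin2\alpha_0}{D}.$$
The last term has positive integral over a period. Hence the period map acts on $E^+$ by a factor of modulus $\Lambda>1$. Its determinant is $1$, so it acts on $E^-$ by a factor of modulus $\Lambda^{-1}$.

### Step 2. A bounded holomorphic Riccati solution

Fix a small $\delta>0$. By (iii) and continuity, there is $T>0$ such that, for all small $\epsilon$,
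$$|q|\le\delta,\qquad\operatorname{dist}((u,p),\Gamma)\le\delta\qquad\text{for }|x-x_0|,|t|\le2T .$$
Integrate (14) along the broken characteristic from $(x,t)$ through $(x+s,t+s)$ to $(x,t+2s)$, with $2s\le\epsilon T_\Gamma$. Since $|q|\le\delta$,
$$p(x,t+2s)-p(x,t)=-\epsilon^{-1}\int_t^{t+2s}\sin u(x,t')\,dt'+O(\delta).$$
By Gronwall's inequality, on each vertical segment of length $\epsilon T_\Gamma$ the pair $(u,p)$ is $O(\delta)$-close to a pendulum motion on $\Gamma$.

Fix $x$ with $|x-x_0|\le T$. Let $t_j=-j\epsilon T_\Gamma$ for $0\le j\le n=\lfloor T/(\epsilon T_\Gamma)\rfloor$. Choose $w_j\in\Gamma$ within $O(\delta)$ of $(u,p)(x,t_j)$, with $w_0=(0,G_0)$. Then $|w_{j+1}-w_j|=O(\delta)$.

Let $\alpha$ be complex with $|\alpha-\alpha_0|\le\delta$. At time $t_j$, use coordinates $(\xi_+,\xi_-)$ relative to unit vectors of $E^\pm(w_j)$. The transfer matrix from $t_{j+1}$ to $t_j$ is then $O(\delta)$-close to a diagonal matrix whose entries have moduli $\Lambda$ and $\Lambda^{-1}$. For a fixed large $C_1$ and small $\delta$, it preserves the cone $|\xi_-|\le C_1\delta|\xi_+|$. On that cone it multiplies $|\xi_+|$ by at least $\Lambda^{1/2}$.

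Start at $t_n$ with a vector of $E^+(w_n)$ independent of $\alpha$, and normalize at $t=0$. We obtain a solution $v^x(t)$ of the time equation, holomorphic in $\alpha$, with
$$v^x(0)=(1,\ m_*+O(\delta)),\qquad|v^x(-T)|\le Ce^{-cT/\epsilon},\qquad m_*=\frac{-i\eta_0}{G_0+\kappa_0}.$$

Let $v(x,t)$ solve both Lax equations, with $v(x_0,\cdot)=v^{x_0}$. Since $A$ is bounded,
$$|v(x,-T)|\le Ce^{(C|x-x_0|-cT)/\epsilon},\qquad|v(x,0)|\ge e^{-C|x-x_0|/\epsilon}.$$
The Wronskian $\det(v(x,t),v^x(t))$ is independent of $t$. Evaluating it at $t=-T$ shows that the angle between $v(x,0)$ and $v^x(0)$ is exponentially small on $\mathcal I=[x_0-2\ell,x_0+2\ell]$, for some fixed $\ell>0$.

Put $h=1/(4\epsilon)$ and $M=(v_2/v_1)(x,0)$. For every large $h>0$, the function $M(x;\eta,h)$ solves
$$m'=h\big(\eta(1-m^2)-2iG(x)\,m\big)\qquad\text{on }\mathcal I. \tag{15}$$
It is holomorphic in $\eta$ on a fixed disc $|\eta-\eta_0|\le2\rho$, and $M=m_*+O(\delta)$ there. We shrink $\ell$ and $\rho$ below as needed.

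### Step 3. Comparison with one-sided solutions

Let $\kappa=\sqrt{G(x)^2-\eta^2}$. We may assume $|\arg\kappa|<\pi/4$ on the disc. The formal solution $\sum h^{-n}m_n(x,\eta)$ of (15) is given by
$$m_0=\frac{-i\eta}{G+\kappa},\qquad-2i\kappa\,m_n=m_{n-1}'+\eta\sum_{j=1}^{n-1}m_jm_{n-j}. \tag{16}$$

Now allow $h$ to be complex, with $|h|\ge h_0$ large. The substitution $m=m_0+(m_1+e)/h$ turns (15) into
$$e'=-2ih\kappa\,e-\eta(m_1+e)^2-m_1' .$$
Suppose $\operatorname{Im}(h\kappa)\le0$ on $\mathcal I$. Then $|e|'\le C$ while $|e|\le1$. So for small $\ell$, the solution with $e=0$ at the left endpoint satisfies $|e|\le1$ on $\mathcal I$. Call the corresponding solution $m^L(x;\eta,h)$. When $\operatorname{Im}(h\kappa)\ge0$ on $\mathcal I$, define $m^R$ in the same way from the right endpoint. Both equal $m_0+O(1/|h|)$, and both are holomorphic in $(\eta,h)$ near these parameter sets.

From now on $|x-x_0|\le\ell$. For real $\eta$,
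$$m^L\sim\sum_{n\ge0}h^{-n}m_n\qquad\text{as }h\to-i\infty. \tag{17}$$
Indeed, the difference $d$ between $m^L$ and the partial sum up to order $n$ satisfies $d'=-(2|h|\kappa+O(1))d+O(|h|^{-n})$.

Next let $h>0$ and $\operatorname{Im}\eta\ge0$. Then $\operatorname{Im}\kappa\le-c\operatorname{Im}\eta$, so $m^L$ is defined. The difference $d=M-m^L$ is $O(\delta)$ and satisfies
$$d'=-(2ih\kappa+O(1))\,d-h\eta\,d^2 .$$
The function $z=d/(1+\eta d/(2i\kappa))$ is comparable to $d$ and satisfies $z'=-(2ih\kappa+O(1))z$. Integrate from the left endpoint, and argue symmetrically for $m^R$. For some $\beta>0$ we get
$$\begin{aligned}|M-m^L|&\le Ce^{-2\beta h|\operatorname{Im}\eta|}&&(\operatorname{Im}\eta\ge0),\\ |M-m^R|&\le Ce^{-2\beta h|\operatorname{Im}\eta|}&&(\operatorname{Im}\eta\le0).\end{aligned} \tag{18}$$

### Step 4. Factorial bounds

We claim that
$$|m_n(x,\eta)|\le C^{n+1}n!\qquad\text{for }|x-x_0|\le\ell,\quad\eta\in[\eta_0-\rho,\eta_0+\rho]. \tag{19}$$
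The proof is a version of the Cauchy–Heine argument behind the Ramis–Sibuya theorem. It is preceded by a frequency filter in the variable $h\eta$.

For $|\arg h|\le\pi/4$, define
$$\mathcal K_hf=\int_{-\rho\operatorname{Re}h}^{\rho\operatorname{Re}h}\frac{\sin\beta\sigma}{\pi\sigma}\,e^{-\sigma^2/h}f(\sigma)\,d\sigma .$$
This operator has two properties.

**(a)** If $f$ is holomorphic and $|f|\le1$ on $|\sigma|\le\rho|h|$, then $\mathcal K_hf=f(0)+O(e^{-c|h|})$.

**(b)** Let $h>0$. If $f$ is holomorphic and $|f|\le e^{-2\beta|\operatorname{Im}\sigma|}$ on the closed upper or lower half of that disc, then $\mathcal K_hf=O(e^{-ch})$.

To prove them, let $\gamma_\pm$ be the two-segment paths from $-\rho\operatorname{Re}h$ to $\rho\operatorname{Re}h$ through $\pm i\nu|h|$, where $\nu=\min(\rho,\beta/8)$. We have
$$|h|\operatorname{Re}(\sigma^2/h)\ge\tfrac12(\operatorname{Re}\sigma)^2-4(\operatorname{Im}\sigma)^2 .$$
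Hence $|e^{-\sigma^2/h}|\,e^{-\beta|\operatorname{Im}\sigma|}\le e^{-c|h|}$ on $\gamma_\pm$. For (b), move the contour to $\gamma_+$ or $\gamma_-$. For (a), move it to $\gamma_+$, split the sine into exponentials, and move the term containing $e^{-i\beta\sigma}$ to $\gamma_-$. The residue at $0$ contributes $f(0)$.

Fix $x$ and $\eta$ as in (19), and put
$$f_h^{L,R}(\sigma)=m^{L,R}(x;\eta+\sigma/h,h).$$
For real $\sigma$ with $|\sigma|\le\rho\operatorname{Re}h$, the function $k=h\kappa(\cdot,\eta+\sigma/h)$ has positive real part on $\mathcal I$, and
$$\operatorname{Im}k^2=2\operatorname{Im}h\,\big((G^2-\eta^2)\operatorname{Re}h-\eta\sigma\big).$$
So for small $\rho$, $\operatorname{Im}k$ has the sign of $\operatorname{Im}h$. We may therefore define, for $|h|\ge h_0$,
$$\mathcal M(h)=\begin{cases}m^R(x;\eta,h),&\pi/4<\arg h<3\pi/4,\\ \mathcal K_hf_h^R,&0<\arg h<\pi/4,\\ \mathcal K_hf_h^L,&-\pi/4<\arg h<0,\\ m^L(x;\eta,h),&-3\pi/4<\arg h<-\pi/4.\end{cases}$$
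For real $\eta$, $m_0$ is imaginary and $m_1$ is real. By (15), the identity $\mathcal M(h)=-\overline{\mathcal M(-\bar h)}$ then holds in the first and last sectors. We use this identity to define $\mathcal M$ in the remaining sector around the negative real axis.

The function $\mathcal M$ is smooth up to the boundary of each sector and is $O(\log|h|)$. Its failure to be holomorphic is $O(e^{-c|h|})$, in each of three senses:

- The jumps across $\arg h=\pm\pi/4$ are this small by (a). On those rays $f_h^R$ and $f_h^L$, respectively, are defined and bounded on the whole disc $|\sigma|\le\rho|h|$, because $|\arg\kappa|<\pi/4$.
- The jump across $\arg h=0$ is $\mathcal K_h(f_h^R-M)-\mathcal K_h(f_h^L-M)$, with $M=M(x;\eta+\sigma/h,h)$. It is this small by (18) and (b).
- Inside the sectors, $\partial_{\bar h}\mathcal M$ comes only from the limits of integration in $\mathcal K_h$, where the Gaussian factor is this small.

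The reflected statements hold in the left half-plane. The Cauchy–Pompeiu formula, applied to $\mathcal M(h)/h$ in each sector and summed, gives
$$\frac{\mathcal M(h)}h=\int\frac{d\mu(\zeta)}{h-\zeta},\qquad\int e^{c|\zeta|}\,d|\mu|(\zeta)\le C,$$
with a smaller $c>0$. The measure $\mu$ is supported in $\{|\zeta|=h_0\}\cup\{|\operatorname{Im}\zeta|\le|\operatorname{Re}\zeta|\}$, and the constants are uniform in $x$ and $\eta$.

Expand as $h\to-i\infty$ and compare with (17). This yields $m_n=\int\zeta^n\,d\mu(\zeta)$, which proves (19).

### Step 5. Recovering the derivatives of $G$

Put $y_n=\eta m_n$. By (16),
$$y_1=\frac{G'}{2\kappa}-\frac{GG'}{2\kappa^2},\qquad-2i\kappa\,y_n=y_{n-1}'+\sum_{j=1}^{n-1}y_jy_{n-j}.$$
Also $(1/\kappa)'=-GG'/\kappa^3$. By induction, for $n\ge1$, $y_n$ is a polynomial in $1/\kappa$ of degree at most $3n-1$, with coefficients that depend only on $x$.

By (19), this polynomial is bounded by $C^{n+1}n!$ on a real interval whose length is bounded below. By Bernstein's inequality, a polynomial of degree $N$ that is bounded by $1$ on such an interval is bounded by $C^N$ on any fixed bounded subset of $\mathbb C$. Therefore $|y_n|\le C^{n+1}n!$ for all complex $|\eta|\le\eta_0$, with a larger $C$.

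By (16), each $m_n$ is holomorphic on that disc and vanishes at $\eta=0$. Cauchy's estimate shows that $a_n=\partial_\eta m_n|_{\eta=0}$ satisfies $|a_n|\le C^{n+1}n!$. Differentiating (16) at $\eta=0$ gives
$$a_0=\frac1{2iG},\qquad a_n=-\frac{a_{n-1}'}{2iG}.$$
In the variable $s=\int_{x_0}^xG$, this reads $a_n=(-1)^n(2i)^{-n-1}\partial_s^n(1/G)$.

Hence $1/G$ is an analytic function of $s$. So is $x=x_0+\int_0^sG^{-1}\,ds$, where $G^{-1}$ means $1/G$, and its derivative does not vanish. The inverse function $s(x)$ is therefore analytic near $x_0$, and so is $G=ds/dx$. This proves (iii) ⇒ (i). ∎
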